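\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diag}{diag}
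\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erfc}{erfc}

\title{Local single ring theorem in the whole plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=U\Sigma V^*$, where $U$ and $V$ are independent Haar unitary or Haar
orthogonal $N\times N$ matrices and $\Sigma\ge0$ is deterministic. We prove the
local single ring theorem for arbitrary $\Sigma$, on every scale and at every
point of the plane, the edges included. The factor $N^\varepsilon$ in the bulk
estimate of Bao, Erd\H os and Schnelli becomes $\log N$, which is optimal for a
high probability bound. For bounded $\Sigma$, no eigenvalue lies more than
$C\sqrt{\log N/N}$ beyond the outer edge. At regular points of the bulk and of
the edges we also reach the scale $N^{-1/2}$ itself: the local statistics are
those of the complex Ginibre ensemble (away from the real axis in the orthogonal
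case). At such points, in the unitary case, the mean square error of the local
law carries no logarithm.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Sigma=\diag(\sigma_1,\dots,\sigma_N)$ be deterministic, with
$\sigma_1\ge\dots\ge\sigma_N\ge0$. We study the eigenvalues
$\lambda_1,\dots,\lambda_N$ of
\begin{equation}
X:=U\Sigma V^*,
\end{equation}
where $U,V$ are independent and Haar distributed on $O(N)$ (the case $\beta=1$)
or on $U(N)$ (the case $\beta=2$). The single ring theorem \cite{GKZ} compares
them with the Brown measure $\rho_\Sigma$ of the product of a Haar unitary and a
free positive element distributed like $\Sigma$. This explicit probability
measure is recalled in Subsection~\ref{ss:limit}. It is carried by the ring
$r_-\le|w|\le r_+$, where
\[
r_+:=(\tr\Sigma^2)^{1/2},\qquad r_-:=(\tr\Sigma^{-2})^{-1/2},
\]
$\tr$ is the normalized trace, and $r_-=0$ if $\Sigma$ is singular. For a test
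function $f$, a point $w_0\in\C$ and an exponent $\alpha$, write
\[
\mathcal E(f):=\frac1N\sum_{i=1}^Nf(\lambda_i)-\int f\,\dd\rho_\Sigma,\qquad
f_{w_0}(w):=N^{2\alpha}f\big(N^\alpha(w-w_0)\big).
\]
Our starting point is the following result.

\begin{thm}[Bao, Erd\H os and Schnelli \cite{BES}]\label{t:BES}
Let $\|\Sigma\|$ be bounded, and let the spectral distribution of $\Sigma$ be
sufficiently close in L\'evy distance to a compactly supported measure
$\mu_\sigma$ that is not a point mass. Let $w_0$ stay in a compact subset of the
open ring of $\mu_\sigma$, let $\alpha\in(0,1/2)$, and let $f$ be smooth,
bounded by a constant and supported in a fixed disc. Then, for all
$\varepsilon,D>0$ and large $N$, with probability at least $1-N^{-D}$,
\[
|\mathcal E(f_{w_0})|\le N^{-1+2\alpha+\varepsilon}\|\Delta f\|_{L^1}.
\]
\end{thm}

\subsection{Local single ring law}
We remove the restrictions on $\Sigma$, $w_0$ and $\alpha$, and sharpen the
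error. For $w\ne0$ set
\begin{equation}\label{kappa}
\kappa(w):=1\quad(\beta=2),\qquad
\kappa(w):=\max_i\frac{|\sigma_i^2-w^2|}{(\sigma_i+|w|)^2}\quad(\beta=1).
\end{equation}
Thus $\kappa\le1$. It is small only if $\beta=1$, $\Sigma$ is close to a scalar
$\sigma$, and $w$ is close to $\pm\sigma$.

\begin{thm}\label{t:main}
There is a numerical constant $C$ with the following property. For every
$N\ge5$, every $\Sigma\ge0$, every $f\in C_c^2(\C)$ and every $u\ge0$, with
probability at least $1-e^{-u}$,
\begin{equation}\label{main}
|\mathcal E(f)|\le\frac CN\int_\C|\Delta f(w)|
\Big(u+\log\frac N{\kappa(w)}\Big)\dd^2w .
\end{equation}
\end{thm}

\begin{cor}\label{c:main}
Let $D\ge1$ and $N\ge5$. If $\beta=1$, assume $\sigma_1\ge(1+N^{-D})\sigma_N$.
For every $w_0\in\C$, $\alpha\in\R$ and $f\in C^2_c(\C)$, with probability at
least $1-N^{-D}$,
\begin{equation}\label{local}
|\mathcal E(f_{w_0})|\le CD\,N^{-1+2\alpha}\log N\,\|\Delta f\|_{L^1}.
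\end{equation}
\end{cor}

The hypothesis for $\beta=1$ holds under the assumptions of
Theorem~\ref{t:BES}.

\begin{rem}[Optimality]
The factor $\log N$ in \eqref{local} cannot be lowered, even in the setting of
Theorem~\ref{t:BES}. Take a disc in the bulk. With probability at least $1/2$ it
contains an eigenvalue. By averaging over the centre, there is a bulk point
$w_0$ that lies within $\epsilon$ of the spectrum with probability at least
$c\epsilon^2$. Let $g\ge0$ be a mollification, on scale $\epsilon$, of
$\log_+\big(N^{-1}/\max(|w-w_0|,\epsilon)\big)$, where $\epsilon<N^{-1}$. Then
$\|\Delta g\|_{L^1}\le4\pi$ and $N\int g\,\dd\rho_\Sigma\le C$. Hence
\[
\P\big(N\mathcal E(g)\ge\log\tfrac1{N\epsilon}-C\big)\ge c\epsilon^2,
\]
and we may take $\epsilon=N^{-2}$.

Nor can $\kappa$ be dropped from \eqref{main}. If $\beta=1$ and $\Sigma=I$, then
$1$ is an eigenvalue with probability $1/2$. The same $g$, with $w_0=1$ and
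$\epsilon\to0$, excludes any bound in terms of $\|\Delta g\|_{L^1}$ alone. For
$\beta=1$ and any $\Sigma\neq0$, however, $\log(1/\kappa)$ has at worst
logarithmic singularities at $\pm\sigma_1$, so \eqref{main} remains effective.
\end{rem}

Theorem~\ref{t:main} allows $O(\log N)$ eigenvalues far outside the ring. The
next result excludes them.

\begin{thm}\label{t:out}
There are numerical constants $c,C>0$ such that, for $N\ge5$, all $\Sigma\ge0$
and all $u>0$,
\[
\P\Big(\max_i|\lambda_i|>r_++\frac{u\|\Sigma\|}{\sqrt N}\Big)\le CNe^{-cu^2}.
\]
If $\Sigma$ is invertible, the same bound holds for
$\P\big(\max_i|\lambda_i|^{-1}>r_-^{-1}+u\|\Sigma^{-1}\|/\sqrt N\big)$.
\end{thm}

The resulting distance $\sqrt{\log N/N}$ has the optimal order. It is attained
by the Ginibre ensemble \cite{Ri}, conditioned on its singular values.

\subsection{Finer results at regular points}
The next two theorems need a mild non-degeneracy condition.

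\begin{assumption}\label{a:reg}
For some constant $\tau\in(0,1)$, the matrix $\Sigma=\Sigma_N$ and the point
$w_0=w_0(N)$ satisfy
\[
\|\Sigma\|\le\tau^{-1},\quad \tr\Sigma^4-(\tr\Sigma^2)^2\ge\tau,\quad
\tau\le|w_0|\le r_+,\quad \rho_\Sigma(\{|w|\le|w_0|\})\ge\tau .
\]
\end{assumption}

This contains the setting of Theorem~\ref{t:BES} and extends it up to and
including the outer edge. For a fixed test function, the logarithm in
\eqref{local} is then absent from the typical error.

\begin{thm}\label{t:L2}
Let $\beta=2$ and $\alpha\in(0,1/2]$, and suppose that Assumption~\ref{a:reg}
holds. For $f\in C_c^2(\C)$,
\[
\big(\E|\mathcal E(f_{w_0})|^2\big)^{1/2}\le C N^{-1+2\alpha},
\]
where $C$ depends only on $\tau$, $\alpha$, $\|f\|_{C^2}$ and the support of $f$.
\end{thm}

At $\alpha=1/2$ we can identify the limit. Let $\varrho$ be the density of
$\rho_\Sigma$ at $w_0$, taken from the inside if $|w_0|=r_+$. Set
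\[
\zeta_i:=\sqrt{\pi N\varrho}\,\frac{\overline{w_0}}{|w_0|}(\lambda_i-w_0),\qquad
K_d(\zeta,\zeta'):=\frac1{2\pi}
e^{\zeta\overline{\zeta'}-\frac{|\zeta|^2+|\zeta'|^2}2}
\erfc\Big(\frac{\zeta+\overline{\zeta'}-2d}{\sqrt2}\Big).
\]
For $d=\infty$ the last factor is read as $2$. Thus $K_\infty$ and $K_0$ are the
bulk and edge kernels of the complex Ginibre ensemble.

\begin{thm}[Universality]\label{t:univ}
Suppose that Assumption~\ref{a:reg} holds and that
$\sqrt{\pi N\varrho}\,(r_+-|w_0|)\to d\in[0,\infty]$. If $\beta=1$, assume also
$\Im w_0\ge\tau$. Then, for every $k\ge1$ and $F\in C_c(\C^k)$,
\[
\lim_{N\to\infty}\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}
F(\zeta_{i_1},\dots,\zeta_{i_k})
=\int_{\C^k}F(\zeta)\det\big[K_d(\zeta_a,\zeta_b)\big]_{a,b=1}^k
\prod_a\dd^2\zeta_a .
\]
\end{thm}

\begin{rem}
The matrix $X^{-1}$ has the same form as $X$, and $\rho_{\Sigma^{-1}}$ is the
image of $\rho_\Sigma$ under $w\mapsto1/w$. So Theorems~\ref{t:L2}
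and~\ref{t:univ} also apply at the inner edge when $\Sigma^{-1}$ is bounded. We
do not prove Theorem~\ref{t:L2} for $\beta=1$. Nor do we treat the microscopic
statistics on the real axis for $\beta=1$, where the real Ginibre limit is
expected. Theorems~\ref{t:main} and~\ref{t:out} have neither restriction.
\end{rem}

\subsection{Summary of previous results}
The single ring phenomenon was predicted by Feinberg and Zee \cite{FZ} and
proved by Guionnet, Krishnapur and Zeitouni \cite{GKZ}. The limit had been
computed by Haagerup and Larsen \cite{HL}; see also \cite{HS}. Rudelson and
Vershynin \cite{RV} removed a hypothesis on the smallest singular value. A
regularity hypothesis was relaxed in \cite{BD}, and removed for bounded $\Sigma$
and $\beta=2$ by Ho and Zhong \cite{HZ}. Convergence of the support is due to
Guionnet and Zeitouni \cite{GZ}; Benaych-Georges \cite{BG1} obtained the rate
$N^{-1/6}\log N$ for $\beta=2$.

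The first local law, on scale $(\log N)^{-1/4}$, is in \cite{BG2}.
Theorem~\ref{t:BES} reached the optimal scale, and \cite{HZ} extended it to
$X+A$. All three results are confined to the bulk. For matrices with independent
entries, local laws \cite{BYY,Yin} and universality \cite{CES,MO} are known in
the bulk and at the edge. To our knowledge, neither an edge local law nor
universality was known for general prescribed singular values.

We draw on the literature on exact formulas. For $\beta=2$, Fyodorov and
Khoruzhenko \cite{FK} computed $\E|\det(X-w)|^2$ and a regularized inverse
moment, and Wei and Fyodorov \cite{WF} computed the mean eigenvalue density. The
comparison of the Schur and $QR$ decompositions in Section~\ref{s:corr}
underlies the work of Dedieu and Shub \cite{DS}, and the joint eigenvalue
density of Kieburg and K\"osters \cite{KK}. It generalizes Kostlan's theorem
\cite{Ko}. In the real case, Schur decompositions were used in this way by
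Edelman \cite{Ed}, and together with spherical polynomials in \cite{ACSS}.

\subsection{Notational conventions}
We write $\F=\R$ for $\beta=1$ and $\F=\C$ for $\beta=2$. A law or a function on
matrices is \emph{bi-invariant} if it is unchanged by left and right
multiplication with $O(n)$, respectively $U(n)$. The symbols $\Tr$, $\per$,
$e_k$ and $\mathbf e_i$ denote the trace, the permanent, the elementary
symmetric polynomials and the coordinate vectors. The positive constants $c,C$
are numerical up to Section~\ref{s:corr}. After that they may depend on $\tau$
and on the other fixed parameters. We write $A=O_\prec(a)$ if
$\P(|A|>N^\varepsilon a)\le N^{-D}$ for all $\varepsilon,D>0$ and large $N$.

\section{Preliminaries and main technical task}

\subsection{The limiting measure}\label{ss:limit}
For a nonzero matrix $B\ge0$ and $y\ge0$, put
\begin{equation}\label{tg}
t_B(y):=\tr\frac{yB}{1+yB},\qquad
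\gamma_B(y)^2:=\frac{\tr B(1+yB)^{-1}}{\tr(1+yB)^{-1}}
=\frac{t_B(y)}{y(1-t_B(y))}.
\end{equation}
Let $\nu_y$ be the spectral distribution of $B$, reweighted by $(1+yb)^{-1}$ and
normalized. Then $\gamma_B(y)^2$ is the mean of $\nu_y$, and
\begin{equation}\label{gprime}
\frac{\dd}{\dd y}\gamma_B^2=-\frac12\iint\frac{(b-b')^2}{(1+yb)(1+yb')}\,
\nu_y(\dd b)\nu_y(\dd b').
\end{equation}
We omit the subscript when $B=\Sigma^2$. If $\Sigma$ is not a scalar, $\gamma$
decreases strictly from $r_+$ to $r_-$. The $S$-transform of $\Sigma^2$ takes
the value $\gamma(y)^{-2}$ at $-t(y)$. So \cite[Theorem 4.4]{HL} says that
$\rho_\Sigma$ is the rotation invariant probability measure with
\begin{equation}\label{HL}
\rho_\Sigma(\{|w|>\gamma(y)\})=t(y)\quad(y\ge0),\qquad
\rho_\Sigma(\{0\})=1-t(\infty).
\end{equation}
If $\Sigma=\sigma I$, it is uniform on $|w|=\sigma$. We need its potential in
variational form; compare \cite{HS}. For $r>0$ define
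\begin{equation}\label{L}
L(r):=\frac12\max_{0\le t\le1}\log\det\big(t\Sigma^2+(1-t)r^2\big).
\end{equation}

\begin{lem}\label{l:pot}
For $w\ne0$ we have $L(|w|)=N\int\log|w-z|\,\rho_\Sigma(\dd z)$. For $r\ge r_+$
we have $L(r)=N\log r$.
\end{lem}

\begin{proof}
The scalar case is immediate. Otherwise put $y=t/((1-t)r^2)$. The $t$-derivative
of the logarithm in \eqref{L} has the sign of $\gamma(y)^2-r^2$. Hence the
maximizer $t_*$ is $0$ for $r\ge r_+$, is $1$ for $r\le r_-$, and equals $t(y)$
for $r=\gamma(y)$. Differentiating \eqref{L} at the maximizer gives
\[
rL'(r)=N(1-t_*)=N\rho_\Sigma(\{|w|\le r\}).
\]
The potential satisfies the same equation, and both functions equal $N\log r$
for large $r$.
\end{proof}

\subsection{Key technical inputs}
The main task is to estimate the logarithmic determinant at a single point.

\begin{thm}\label{t:det}
Let $N\ge5$, $w\ne0$ and $\kappa(w)>0$. For all $u\ge0$,
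\[
\P\Big(\big|\log|\det(X-w)|-L(|w|)\big|>u\Big)
\le CN^5\kappa(w)^{-1/2}e^{-u/18}.
\]
\end{thm}

It follows from two propositions, proved in Sections~\ref{s:mom}
and~\ref{s:smin}. Write $G:=(X-w)^{-1}$, with $\|G\|=\infty$ if $X-w$ is
singular.

\begin{pro}\label{p:mom}
For $N\ge5$, $w\ne0$ and $K\ge1$,
\begin{align}
\E|\det(X-w)|^2&\le(N+1)e^{2L(|w|)},\label{pos}\\
\E\big[|\det(X-w)|^{-2}\one(\|wG\|<K)\big]&\le CN^5K^{16}e^{-2L(|w|)}.\label{neg}
\end{align}
The bound \eqref{pos} holds for all $N\ge1$.
\end{pro}

\begin{pro}\label{p:smin}
If $N\geq 5$, $w\ne0$, $\kappa(w)>0$ and $K\ge1$, then
$\P(\|wG\|\ge K)\le CN^3(\kappa(w)K)^{-1/2}$.
\end{pro}

Up to the exponents, Proposition~\ref{p:smin} is due to Rudelson and Vershynin
\cite{RV} for $\beta=2$. For $\beta=1$ their bound depends on $\|\Sigma\|$,
which we must avoid. We therefore give a short proof for both cases.

\subsection{Outline of the strategy of proof}
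The proof in \cite{BES} goes through a local law for the Hermitization of $X-w$.
That requires a stability estimate which degenerates at the edges. We instead
show that the second moment and a regularized inverse second moment of the
determinant are governed by the same number $L(|w|)$, up to powers of $N$.
Markov's inequality then locates $\log|\det(X-w)|$ within $O(\log N)$, and no
stability analysis is needed.

For the remaining theorems, Section~\ref{s:corr} expresses the $k$-point
function through $k$ diagonal blocks of the $QR$ decomposition of $X$.
Section~\ref{s:diag} shows that the diagonal entries follow a deterministic
profile, with martingale fluctuations of order $N^{-1/2}$.
Section~\ref{s:fine} combines the two.

\section{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:main}}

\begin{proof}[Proof of Theorem~\ref{t:det}]
By \eqref{pos}, the upper deviation has probability at most $(N+1)e^{-2u}$. By
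\eqref{neg} and Proposition~\ref{p:smin}, the lower deviation has probability at
most $CN^5K^{16}e^{-2u}+CN^3(\kappa K)^{-1/2}$. Take $K=e^{u/9}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $\Lambda(w):=\big|\log|\det(X-w)|-L(|w|)\big|$. Green's formula and
Lemma~\ref{l:pot} give
\[
2\pi N|\mathcal E(f)|\le\int|\Delta f(w)|\Lambda(w)\,\dd^2w .
\]
By Theorem~\ref{t:det},
$\E\exp\big(\Lambda(w)/36-C\log(N/\kappa(w))\big)\le1$ for almost every $w$. Let
$\nu$ be the probability measure proportional to $|\Delta f|\,\dd^2w$. Jensen's
inequality yields
\[
\E\exp\int\Big(\frac{\Lambda}{36}-C\log\frac N\kappa\Big)\dd\nu\le1,
\]
and Markov's inequality proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
For $\beta=1$ we have
$\kappa(w)\ge\max_i\big|\sigma_i-|w|\big|/(\sigma_i+|w|)\ge cN^{-D}$. Now apply
\eqref{main} with $u=D\log N$, and use
$\|\Delta f_{w_0}\|_{L^1}=N^{2\alpha}\|\Delta f\|_{L^1}$.
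\end{proof}

\section{Moments of the determinant}\label{s:mom}

We prove Proposition~\ref{p:mom}. By scaling, assume $|w|=1$. Since $V^*XV$ has
the law of $U\Sigma$, we may work with $M:=U\Sigma-w$. Let $t$ be a maximizer in
\eqref{L} and put $Q:=t\Sigma^2+1-t$, so that $\det Q=e^{2L}\geq 1$.

\subsection{The positive moment}
Expand in principal minors:
\[
\det M=\sum_{I\subset\{1,\dots,N\}}(-w)^{N-|I|}\det U_{II}\prod_{i\in I}\sigma_i .
\]
Multiplying $U$ by diagonal sign matrices shows that the terms are orthogonal in
$L^2$. The Cauchy--Binet formula and permutation invariance give
$\E|\det U_{II}|^2=\binom N{|I|}^{-1}$. As in \cite{FK}, we obtain
\[
\E|\det M|^2=\sum_k\frac{e_k(\Sigma^2)}{\binom Nk}
=(N+1)\int_0^1\det\big(t'\Sigma^2+1-t'\big)\dd t' .
\]
This proves \eqref{pos}.

\subsection{The inverse moment for $\beta=2$}
Let $x$ be uniform on the unit sphere of $\F^n$. Polar coordinates in a Gaussian
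integral give, for invertible $T$,
\begin{equation}\label{polar}
\E_x|Tx|^{-\beta n}=|\det T|^{-\beta}.
\end{equation}
Therefore
\[
|\det M|^{-2}\one(\|M^{-1}\|<K)\le K^2\,\E_x\big[|Mx|^{-2N}\min(1,|Mx|^2)\big].
\]
Fix $x$. The vector $U\Sigma x$ is uniform on the sphere of radius
$a:=|\Sigma x|$ in $\R^{2N}$. Newton's theorem and the Poisson kernel give
\[
\E_U|Mx|^{2-2N}=\max(a,1)^{2-2N},\qquad
\E_U|Mx|^{-2N}=\frac{a^{2-2N}}{a^2-1}\quad(a>1).
\]
Use the first identity for $a^2\le2$ and the second for $a^2>2$. This yields
\[
\E_U\big[|Mx|^{-2N}\min(1,|Mx|^2)\big]\le2\max(a,1)^{-2N}\le2(x^*Qx)^{-N}.
\]
By \eqref{polar}, the $x$-average of the right side is $2/\det Q$. This proves
\eqref{neg} for $\beta=2$.

\subsection{The inverse moment for $\beta=1$}
By Fatou's lemma we may assume that $\Sigma$ is invertible. Identify $x\in\C^N$
with the real $N\times2$ matrix $(\Re x,\Im x)$. Then $Mx=U\Sigma x-x\Omega$ for
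some $\Omega\in SO(2)$, and this real linear map has Jacobian $|\det M|^2$.

Write $\Gamma(x):=x^Tx$. For $x$ of rank two put $A_1:=\Gamma(\Sigma x)$ and
$A_2:=\Gamma(x\Omega)$. Choose $T\in GL_2(\R)$ with
$T^TA_1T=\diag(\alpha_1,\alpha_2)$ and $T^TA_2T=I$. Define $H=H(x)$ by
\[
T^THT=\diag\big(\max(\alpha_1,1),\max(\alpha_2,1)\big).
\]
Then $A_1,A_2\le H\le A_1+A_2$. The next lemma replaces Newton's theorem.

\begin{lem}\label{l:newton}
$\E_U\det\Gamma(Mx)^{-(N-5)/2}\le CN^2\det H(x)^{-(N-5)/2}$.
\end{lem}

\begin{proof}
Let $a=U\Sigma xT$ and $b=x\Omega T$. Their columns $a_j$, respectively $b_j$,
are orthogonal, with squared lengths $\alpha_j$, respectively $1$. The matrix
$Z=b^Ta\diag(\alpha_j^{-1/2})$ is distributed as a $2\times2$ corner of a Haar
orthogonal matrix. Its density on $\{\|Z\|<1\}$ is $c_N\det(I-Z^TZ)^{(N-5)/2}$
\cite[Chapter 7]{Ea}. Integrating over $\|Z\|\le N^{-1/2}$ shows that
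$c_N\le CN^2$.

The squared volume spanned by $a_1,a_2,b_1,b_2$ is
$\alpha_1\alpha_2\det(I-Z^TZ)$. The same volume is spanned by $a_1-b_1$,
$a_2-b_2$ and, for each $j$, the shorter of $a_j$ and $b_j$. Hence
\[
\alpha_1\alpha_2\det(I-Z^TZ)\le\det\Gamma(a-b)\prod_j\min(\alpha_j,1).
\]
Since $a-b=(Mx)T$, this says that $\det(I-Z^TZ)/\det\Gamma(Mx)\le1/\det H$. The
matrix $\Gamma(Mx)$ is a function of $Z$. Raise the inequality to the power
$(N-5)/2$ and integrate over $Z$.
\end{proof}

Let $\varphi(y):=(N/2\pi)^Ne^{-N\Tr\Gamma(y)/2}$, a probability density on
$\R^{N\times2}$. For a numerical $c_0>0$ and all $N\ge5$, it gives mass at least
$1/2$ to $\mathcal G:=\{y:c_0\le\Gamma(y)\le c_0^{-1}\}$. Apply $e^{-g}\le1/(eg)$
to the eigenvalues of $\Gamma(y)$. On $\mathcal G$ this gives
\[
\varphi(y)\le\Big(\frac N{2\pi e}\Big)^N\det\Gamma(y)^{-N/2}
\le C\Big(\frac N{2\pi e}\Big)^N\det\Gamma(y)^{-(N-5)/2}.
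\]
Suppose that $Mx\in\mathcal G$ and $\|M^{-1}\|<K$. Then $|x|\le CK$ and
$|\Sigma x|\le|Mx|+|x|\le CK$. Also $\Gamma(Mx)\le2(A_1+A_2)\le4H$. So
$c\le H(x)\le CK^2$. Since
$|\det M|^{-2}\le2\int(\varphi\one_{\mathcal G})(Mx)\,\dd x$,
Lemma~\ref{l:newton} gives
\begin{equation}\label{negint}
\E\big[|\det M|^{-2}\one(\|M^{-1}\|<K)\big]
\le CN^2K^{10}\Big(\frac N{2\pi e}\Big)^N
\int_{c\le H(x)\le CK^2}\det H(x)^{-N/2}\dd x .
\end{equation}

A grid of mesh $c'/N$ provides at most $C(NK^2)^3$ positive definite matrices
$H_0$ such that each $H$ in this range satisfies $H\le H_0\le(1+1/N)H$ for one of
them. For such $H_0$ we have $tA_1+(1-t)A_2\le H_0$, and therefore
\[
\det H^{-N/2}\le e^{N+1}\det H_0^{-N/2}
\exp\Big(-\frac N2\Tr H_0^{-1}\big(tA_1+(1-t)A_2\big)\Big).
\]
The integral of the exponential over all $x$ factorizes over the rows of $x$. It
equals
\[
\Big(\frac{2\pi}N\Big)^N\prod_{i=1}^N
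\det\big(t\sigma_i^2H_0^{-1}+(1-t)\Omega H_0^{-1}\Omega^T\big)^{-1/2}
\le\Big(\frac{2\pi}N\Big)^N\frac{\det H_0^{N/2}}{\det Q}.
\]
Here we used Minkowski's inequality
$\det(P+P')^{1/2}\ge\det P^{1/2}+\det P'^{1/2}$ for nonnegative $2\times2$
matrices. Summing over $H_0$ and inserting the result in \eqref{negint} proves
\eqref{neg}. \qed

\section{The smallest singular value}\label{s:smin}

We prove Proposition~\ref{p:smin}, again with $|w|=1$. As in \cite{RV}, we use
the invariance of the law of $X$ under simple perturbations of the Haar factor.

Suppose first that $\beta=1$ and that $X-w$ is invertible. Put
$\mathcal C:=(X+w)G=I+2wG$, and let $\mathcal C_s$ be its symmetric part. For a
real unit vector $v$,
\begin{equation}\label{refl}
\frac{\det\big((I-2vv^T)X-w\big)}{\det(X-w)}=1-2v^TXGv=-v^T\mathcal C_sv .
\end{equation}
Taking the symmetric part of $(X-w)^T\mathcal C(X-w)=(X^T-w)(X+w)$ gives
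\[
(X-w)^T\mathcal C_s(X-w)=X^TX-w^2 .
\]
Test this on the real unit eigenvectors of $X^TX$. We get
$|\sigma_i^2-w^2|\le\|\mathcal C_s\|(\sigma_i+1)^2$ for all $i$, that is,
\begin{equation}\label{Cs}
\|\mathcal C_s\|\ge\kappa(w).
\end{equation}

\emph{Step 1: invertibility.} The function $U\mapsto\det(U\Sigma-w)$ is real
analytic. Its second moment, computed above, is positive. For $\beta=2$ it is
therefore almost surely nonzero. For $\beta=1$ it is not identically zero on one
component of $O(N)$, and hence not on the other, by \eqref{refl} and \eqref{Cs}.
So $G$ exists almost surely.

\emph{Step 2: rotations.} Let $S=\ii vv^*$ with $|v|=1$ if $\beta=2$, and
$S=\mathbf e_i\mathbf e_j^T-\mathbf e_j\mathbf e_i^T$ if $\beta=1$. Then
$p(\theta):=\det(e^{\theta S}X-w)$ is a nonzero trigonometric polynomial of
degree at most one. Factorizing it gives
$|p'/p|\le1+\sum_l|e^{\ii\theta}-z_l|^{-1}$, with at most two points $z_l$. So
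$|p'/p|>K$ on a set of angles of measure at most $C/K$. For each $\theta$, the
ratio $p'/p$ has the law of $\Tr SXG=\Tr S+w\Tr SG$. Hence
\[
\P(|\Tr SG|>K)\le C/K .
\]
For $\beta=2$, polarization gives $\P(|G_{ij}|>K)\le C/K$. For $\beta=1$ we get
the same bound for $G_{ij}-G_{ji}$.

\emph{Step 3: reflections, for $\beta=1$.} The pair $(X,(I-2vv^T)X)$ is
exchangeable. By \eqref{refl}, $|v^T\mathcal C_sv|$ has the same law as its
reciprocal. By conjugation invariance this law does not depend on $v$. We may
thus take $v=g/|g|$, where $g$ is an independent standard Gaussian vector.

By \eqref{Cs}, the real or the imaginary part of $\mathcal C_s$ is a real
symmetric matrix $A$ with $\|A\|\ge\kappa/2$. Diagonalize $A$, and condition on
all coordinates of $g$ except one that belongs to an eigenvalue of largest
modulus. As $|g|$ is independent of $v$ and $\P(|g|^2\le2N)\ge1/2$,
\[
\P\big(|v^TAv|\le\epsilon\mid X\big)\le2\,\P\big(|g^TAg|\le2N\epsilon\mid X\big)
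\le C(N\epsilon/\kappa)^{1/2}.
\]
Hence $\P(|v^T\mathcal C_sv|\ge K)\le C(N/\kappa K)^{1/2}$ for every fixed $v$.
Polarization gives the same bound for $G_{ij}+G_{ji}$.

In both cases $\P(|G_{ij}|\ge K)\le C(N/\kappa K)^{1/2}$. Since
$\|G\|\le N\max_{i,j}|G_{ij}|$, a union bound completes the proof. \qed

\section{Correlation functions and the proof of Theorem~\ref{t:out}}\label{s:corr}

For invertible $X$, let $R$ be the upper triangular matrix with positive
diagonal entries $R_1,\dots,R_N$ such that $R^*R=X^*X$. Thus $R_s$ is the
distance from the $s$th column of $X$ to the span of the preceding columns. The
columns are exchangeable, so
\begin{equation}\label{mono}
R_{s+1}\ \text{is stochastically smaller than}\ R_s .
\end{equation}

Put $q:=2/\beta$, $\C_2:=\C\setminus\{0\}$ and $\C_1:=\{\Im z>0\}$. Let $R^{(s)}$
be the $q\times q$ diagonal block of $R$ that starts in row $s$. Let the $O_s$ be
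Haar distributed on $U(1)$, respectively $O(2)$, independently of each other and
of $R$. Let $z_s$ be the eigenvalue of $O_sR^{(s)}$ in $\C_\beta$. If there is
none, every term containing $z_s$ is read as zero.

For $\mathbf j\in\Z^k$ and $z\in\C_\beta^k$ define
\[
\mathcal N^{(2)}_{\mathbf j}(z):=\big|\det[z_a^{j_b}]_{a,b}\big|^2,\qquad
\mathcal N^{(1)}_{\mathbf j}(z):=\frac1{\prod_a(\bar z_a-z_a)}
\det\left[\begin{matrix}z_a^{j_b}&z_a^{j_b+1}\\
\bar z_a^{j_b}&\bar z_a^{j_b+1}\end{matrix}\right]_{a,b},
\]
where the second determinant has size $2k$. Finally, set
\[
W^{(\beta)}_{\mathbf s}(z):=
\frac{\mathcal N^{(\beta)}_{-\mathbf s}(z)}{\per[|z_a|^{-2s_b}]_{a,b}} .
\]
This weight is unchanged by a common shift of the $s_b$. It equals $1$ for $k=1$.

\begin{pro}\label{p:corr}
Let $\Sigma$ be invertible, or let $X$ have a bi-invariant density. For $kq<N$
and $F\in C_c(\C_\beta^k)$,
\begin{equation}\label{corr}
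\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}F(\lambda_{i_1},\dots,\lambda_{i_k})
=\sum_{\mathbf s}\E\big[(FW^{(\beta)}_{\mathbf s})(z_{s_1},\dots,z_{s_k})\big].
\end{equation}
The sum is over $\mathbf s\in\{1,\dots,N-q+1\}^k$ with $|s_a-s_b|\ge q$ for
$a\ne b$.
\end{pro}

\begin{proof}
Let $X_\epsilon:=X+\epsilon Z$, where $Z$ is independent and uniform on the unit
ball of the operator norm. Both sides of \eqref{corr} are expectations of
bounded continuous functions on invertible matrices. Replacing $X$ by
$X_\epsilon$, we may assume that $X$ has a bi-invariant density $p$.

\emph{Step 1: two decompositions.} Fix block sizes $\mathbf n=(n_1,\dots,n_m)$
with sum $N$. Let $h(Y_1,\dots,Y_m)$ be the integral of $p$ over all block upper
triangular matrices with diagonal blocks $Y_a$. It is bi-invariant in each
block. It is also symmetric under permutations of the blocks. Indeed, merge two
adjacent blocks into one, and note that
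\[
\begin{pmatrix}Y&T\\0&Y'\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}Y'^*&T^*\\0&Y^*\end{pmatrix}
\]
have the same singular values.

Write $X=OTO^*$ or $X=OT$, with $T$ block upper triangular and $O$ in a section
of the flag manifold of type $\mathbf n$. Put $\omega=O^*\dd O$. The strictly
lower blocks of $O^*\dd X\,O$, respectively $O^*\dd X$, are those of
$\omega T-T\omega$, respectively $\omega T$. These maps of $(\omega_{ba})_{b>a}$
are triangular. Their diagonal parts are
$\omega_{ba}\mapsto\omega_{ba}Y_a-Y_b\omega_{ba}$ and
$\omega_{ba}\mapsto\omega_{ba}Y_a$.

Let $c_{\mathbf n}$ be the volume of the flag manifold. It is symmetric in
$\mathbf n$ and multiplicative under refinement. Let $\Res(Y,Y')$ be the product
of all differences between an eigenvalue of $Y$ and one of $Y'$. For a function
$\Psi$ of the spectra of the blocks, the area formula gives
\begin{equation}\label{schur}
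\E\sum_{X\text{-invariant flags}}\Psi
=c_{\mathbf n}\int\Psi\,h\prod_{a<b}|\Res(Y_a,Y_b)|^\beta\prod_a\dd Y_a .
\end{equation}
It also shows that the diagonal blocks of $R$, multiplied on the left by
independent Haar matrices, have the joint density
\begin{equation}\label{QR}
c_{\mathbf n}\,h(Y_1,\dots,Y_m)\prod_a|\det Y_a|^{\beta(n_{a+1}+\dots+n_m)} .
\end{equation}

\emph{Step 2: averaging over the last block.} Take $\mathbf n=(q,\dots,q,n)$,
with $n=N-kq$. Let $z_a\in\C_\beta$ be the eigenvalue of $Y_a$, and call the last
block $Y$. The eigenvalues of $X$ are almost surely simple. So \eqref{schur}
expresses the left side of \eqref{corr} as $c_{\mathbf n}\int F(z)\,h\,\mathcal J$,
where
\[
\mathcal J=\prod_{a<b\le k}|\Res(Y_a,Y_b)|^\beta\prod_{a\le k}|\det(z_a-Y)|^2 .
\]

For a set $J\subset\{0,\dots,N-1\}$ of size $kq$, define the partition
$\mu=\mu(J)$ by requiring that $\{\mu_i+n-i\}_{i=1}^n$ be the complement of $J$.
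Let $s_\mu(Y)$ be the Schur polynomial of the eigenvalues of $Y$. The dual Cauchy
identity reads
\begin{equation}\label{cauchy}
\prod_{a<b}(x_b-x_a)\prod_{a=1}^{kq}\det(x_a-Y)
=\sum_J(-1)^{|\mu|}s_\mu(Y)\det[x_a^j]_{a\le kq,\,j\in J}.
\end{equation}

Let $\pi_\mu$ be the representation with character $s_\mu$, and let $v$ be its
unit highest weight vector. Let $R_i(Y)$ denote the diagonal entries of the
triangular factor of $Y$. Write $\langle\cdot\rangle$ for the average over a Haar
matrix $O$. Since $\pi_\mu(R)v=\prod_iR_i^{\mu_i}v$ for upper triangular $R$,
Schur orthogonality gives, for $\beta=2$,
\[
\big\langle s_\mu(OY)\overline{s_\nu(OY)}\big\rangle
=\delta_{\mu\nu}\big\langle|\pi_\mu(YO)v|^2\big\rangle
=\delta_{\mu\nu}\Big\langle\prod_iR_i(YO)^{2\mu_i}\Big\rangle .
\]

For $\beta=1$, the $O(n)$-fixed vectors of $\pi_\mu$ form a line if all parts of
$\mu$ are even, and vanish otherwise \cite[Chapter VII, \S3]{Ma}. So
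$\langle s_\mu(OY)\rangle=0$ unless all parts are even. In the even case let
$v_0$ be a fixed unit vector. Then $v_0^*v\neq0$, since otherwise $v_0$ would be
orthogonal to all $\pi_\mu(OR)v$. As $\langle\pi_\mu(O)\rangle=v_0v_0^*$,
\[
\langle s_\mu(OY)\rangle=v_0^*\pi_\mu(Y)v_0
=\frac{\langle v_0^*\pi_\mu(YO)v\rangle}{v_0^*v}
=\Big\langle\prod_iR_i(YO)^{\mu_i}\Big\rangle .
\]
All parts of $\mu(J)$ are even exactly when $J$ is a disjoint union of pairs
$\{j,j+1\}$.

For $\beta=2$, $\mathcal J$ is the squared modulus of \eqref{cauchy} at $x=z$.
For $\beta=1$, it is \eqref{cauchy} at $x=(z_1,\bar z_1,\dots,z_k,\bar z_k)$,
divided by $\prod_a(\bar z_a-z_a)$. In both cases the bi-invariance of $h$ lets
us replace $\mathcal J$ by
\[
\sum_J\mathcal N^{(\beta)}_{\mathbf j}(z)\prod_iR_i(Y)^{\beta\mu_i},
\]
where $J$ runs over the disjoint unions of $k$ intervals $\{j_b,\dots,j_b+q-1\}$.

\emph{Step 3: conclusion.} Apply \eqref{QR}, with blocks of size one, to the
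bi-invariant function $Y\mapsto h(Y_1,\dots,Y_k,Y)$. The left side of
\eqref{corr} becomes
$\sum_J\int F\mathcal N^{(\beta)}_{\mathbf j}h_J\prod_a\dd Y_a$, where
\[
h_J:=c_{(q,\dots,q,1,\dots,1)}\int h(Y_1,\dots,Y_k,y_1,\dots,y_n)
\prod_i|y_i|^{\beta(\mu_i+n-i)}\dd y_i .
\]
Choose an ordering of the $j_b$ and put $s_a=N-q+1-j_a$. By \eqref{QR} and the
symmetry of $h$, the blocks $O_{s_a}R^{(s_a)}$ have the joint density
$h_J\prod_a|\det Y_a|^{\beta j_a}$. On the support of $F$ we have
$|\det Y_a|^\beta=|z_a|^2$. The sum of these densities over the $k!$ orderings is
thus $h_J\per[|z_a|^{2j_b}]$. This proves \eqref{corr}.
\end{proof}

We record one more consequence of \eqref{QR}. Put $\eta_s:=\log R_s$ and let
$\beta=2$. When $X$ has a density, $(\eta_s,\eta_{s+m})$ has density
$e^{m(\eta-\eta')}$ times a symmetric function of $(\eta,\eta')$. Let $\Psi$ be
bounded, continuous, symmetric and zero on the diagonal. Then
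\begin{equation}\label{tilt}
\E\big[\Psi(\eta_s,\eta_{s+m})\tanh(m|\eta_s-\eta_{s+m}|)\big]
=\E\big[\Psi(\eta_s,\eta_{s+m})\sgn(\eta_s-\eta_{s+m})\big].
\end{equation}
By approximation, \eqref{tilt} holds for every invertible $\Sigma$.

\begin{proof}[Proof of Theorem~\ref{t:out}]
Let $r>r_+$. We work with $X_\epsilon$, where $\epsilon<r-r_+$. Then
$\tr X_\epsilon^*X_\epsilon\le r^2$. By \eqref{corr} with $k=1$ and by
\eqref{mono}, the expected number of eigenvalues in $\C_\beta$ of modulus greater
than $r$ is at most $2N\,\P(R_1>r)$.

For $\beta=1$ we must also count real eigenvalues. By \eqref{schur} and
\eqref{QR} with $\mathbf n=(1,N-1)$, the expected number of those of modulus
greater than $r$ is
\[
\E\big[\one(|Y_1|>r)\,|Y_1|^{1-N}|\det(Y_2-Y_1)|\big].
\]
Here $|Y_1|=R_1$, and $Y_2$ is bi-invariant given $Y_1$. On $\{|Y_1|>r\}$ we have
$\Tr Y_2^TY_2\le Nr^2-Y_1^2\le(N-1)Y_1^2$. Condition on $Y_1$ and on the singular
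values of $Y_2$. By \eqref{pos} and Lemma~\ref{l:pot}, the expectation is at most
$\sqrt N\,\P(R_1>r)$.

Letting $\epsilon\to0$ gives
$\P(\max_i|\lambda_i|>r)\le3N\,\P(|\Sigma x|\ge r)$, with $x$ uniform on the unit
sphere. The function $|\Sigma x|$ is $\|\Sigma\|$-Lipschitz and has mean at most
$r_+$. Concentration on the sphere proves the first claim. The second is the
first applied to $X^{-1}$.
\end{proof}

\section{The diagonal of the triangular factor}\label{s:diag}

From now on Assumption~\ref{a:reg} holds. Replace $\Sigma$ by $\Sigma+\epsilon_N$,
with $\epsilon_N>0$ sufficiently small, and $\tau$ by $\tau/2$. By continuity, it
is then enough to treat invertible $\Sigma$.

\subsection{Determinants of random compressions}
Let $B$ be a positive definite $n\times n$ matrix with $cN\le n\le N$,
$\|B\|\le C$ and $\tr B\ge c$. Fix a constant $\bar y>0$. On $[0,\bar y+1]$, the
functions $t_B$ and $\gamma_B$ in \eqref{tg} have bounded derivatives of every
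order, and $t_B'$, $1-t_B$ and $\gamma_B$ are bounded below. Define $\ell_B$ on
$[0,nt_B(\bar y)]$ by
\[
\ell_B(0)=0,\qquad \ell_B'(nt_B(y))=\log\gamma_B(y)^2 .
\]
Then, for all $k\ge1$,
\begin{equation}\label{ell}
|\ell_B^{(k)}|\le C_kN^{1-k},\qquad\ell_B'(0)=\log\tr B,\qquad
\ell_B''(0)=-\frac1n\Big(\frac{\tr B^2}{(\tr B)^2}-1\Big).
\end{equation}

\begin{lem}\label{l:D}
Let $\mathcal D_s$ be the determinant of the compression of $B$ to a uniformly
random $s$-dimensional subspace of $\F^n$. Then
$\log\mathcal D_s=\ell_B(s)+O_\prec(1)$, uniformly in $B$ and in
$1\le s\le nt_B(\bar y)$.
\end{lem}

\begin{proof}
Let $m_s:=\min_{y>0}y^{-s}\det(1+yB)$. The minimum is attained where
$nt_B(y)=s$. Differentiating in $s$ and using \eqref{tg}, and then Stirling's
formula, we find
\[
\ell_B(s)=\log m_s+s\log\frac sn+(n-s)\log\Big(1-\frac sn\Big)
=\log m_s-\log\binom ns+O(\log n).
\]
The Cauchy--Binet formula gives
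$\E\mathcal D_s=e_s(B)/\binom ns\le m_s/\binom ns\le n^Ce^{\ell_B(s)}$.

For the other direction, apply \eqref{polar} inside the subspace. With $x$
uniform on the unit sphere of $\F^n$,
\[
\E\mathcal D_s^{-\beta/2}=\E(x^*Bx)^{-\beta s/2}
=\frac{\Gamma(\frac{\beta n}2)}{\Gamma(\frac{\beta s}2)\Gamma(\frac{\beta(n-s)}2)}
\int_0^\infty\Big(\frac{y^s}{\det(1+yB)}\Big)^{\beta/2}\frac{\dd y}y .
\]
The second equality follows by writing $x$ as a normalized Gaussian vector and
using $a^{-p}=\Gamma(p)^{-1}\int_0^\infty y^{p-1}e^{-ay}\dd y$. The logarithm of
$y^s/\det(1+yB)$ has derivative $s-nt_B(y)$ with respect to $\log y$. This is at
least $1/2$ for $y\le1/(2n\|B\|)$, and at most $-1$ for $y\ge\bar y+1$. So the
integral is at most $Cm_s^{-\beta/2}\log n$, and
$\E\mathcal D_s^{-\beta/2}\le n^Ce^{-\beta\ell_B(s)/2}$. Markov's inequality
finishes the proof.
\end{proof}

\subsection{Profile and fluctuations}
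Define $y_0$ by $\gamma(y_0)=|w_0|$. By \eqref{tg}, \eqref{HL} and
Assumption~\ref{a:reg}, $y_0\le\tau^{-3}$. Put
\[
\ell:=\ell_{\Sigma^2},\quad s_0:=Nt(y_0),\quad s_*:=Nt(y_0+1),\quad
\bar\eta_s:=\tfrac12\ell'(s),\quad\delta:=-\ell''(s_0).
\]
Then $s_*-s_0\ge cN$ and $N-s_*\ge cN$. By \eqref{gprime}, $-\ell''$ is of exact
order $1/N$ on $[0,s_*]$. By \eqref{HL},
\begin{equation}\label{delta}
\bar\eta_{s_0}=\log|w_0|,\qquad\delta=\frac1{\pi N\varrho|w_0|^2}.
\end{equation}

Let $\mathbf v_s:=V^*\mathbf e_s$, and let $\mathcal F_s$ be generated by
$\mathbf v_1,\dots,\mathbf v_s$. Let $B_s$ be the Schur complement of $\Sigma^2$
with respect to the span of these vectors. It is an $\mathcal F_s$-measurable
operator on their orthogonal complement, and
\begin{equation}\label{chol}
R_s^2=\mathbf v_s^*B_{s-1}\mathbf v_s,\qquad
R_sR_{s,s+1}=\mathbf v_s^*B_{s-1}\mathbf v_{s+1}.
\end{equation}
Given $\mathcal F_s$, the remaining vectors form a Haar basis of that complement.
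So $R_{s+1}^2\cdots R_{s+m}^2$ is the determinant of a random $m$-dimensional
compression of $B_s$.

Extended by zero, $B_s$ is $\Sigma^2$ minus a nonnegative matrix of rank $s$.
Hence $\|B_s\|\le C$. For $s\le s_*$ and $y=y_0+2$, interlacing also gives
\[
\Tr B_s\ge\sum_{i>s}\sigma_i^2\ge\frac{Nt(y)-s}y\ge cN .
\]
Thus Lemma~\ref{l:D} applies to $B_s$, conditionally on $\mathcal F_s$, with
deterministic constants. Put
\[
a_s:=\tr B_s,\qquad\delta_s:=\frac1{N-s}\Big(\frac{\tr B_s^2}{a_s^2}-1\Big),\qquad
\xi_s:=\frac{R_s^2}{a_{s-1}}-1 .
\]
The $\xi_s$ are martingale differences. By concentration on the sphere, for
$s\le s_*$,
\begin{equation}\label{subg}
\P(|\xi_s|>x\mid\mathcal F_{s-1})\le2e^{-cNx^2}.
\end{equation}

\begin{lem}\label{l:prof}
Uniformly in $0\le s\le s_*$,
\[
\log a_s=\ell'(s)+O_\prec(N^{-1}),\qquad\delta_s=-\ell''(s)+O_\prec(N^{-2}).
\]
\end{lem}

\begin{proof}
Let $\Theta(m):=\ell_{B_s}(m)-\ell(s+m)+\ell(s)$ for $0\le m\le cN$. Apply
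Lemma~\ref{l:D} to $\Sigma^2$ at the indices $s$ and $s+m$, and to $B_s$ at the
index $m$. This gives $\Theta(m)=O_\prec(1)$ for integer $m$.

Fix $k\ge3$ and put $m_0:=\lfloor N^{1-1/k}\rfloor$. By \eqref{ell}, $\Theta$
differs on $[0,km_0]$ by $O(1)$ from its Taylor polynomial of degree $k-1$ at
zero. This polynomial is thus $O_\prec(1)$ at the $k$ points
$0,m_0,\dots,(k-1)m_0$. By interpolation, $\Theta'(0)=O_\prec(m_0^{-1})$ and
$\Theta''(0)=O_\prec(m_0^{-2})$. Since $k$ is arbitrary, \eqref{ell} gives the
claim.
\end{proof}

\begin{cor}\label{c:prof}
The following statements hold.

(i) Uniformly in $1\le s\le s_*$, we have
$\eta_s=\bar\eta_s+\xi_s/2+O_\prec(N^{-1})$.

(ii) For every $D>0$, large $N$ and all $1\le s\le N$,
\[
\P\Big(\sgn(s_0-s)\big(\eta_s-\log|w_0|\big)\le c\frac{|s-s_0|}N\Big)
\le Ce^{-c(s-s_0)^2/N}+N^{-D}.
\]

(iii) Any fixed number of the variables $\xi_s/\sqrt\delta$, with distinct
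indices satisfying $s-s_0=O(\sqrt N)$, converge jointly to independent
$N(0,2/\beta)$ variables.
\end{cor}

\begin{proof}
We have $2\eta_s=\log a_{s-1}+\log(1+\xi_s)$. So (i) follows from
Lemma~\ref{l:prof} and \eqref{subg}.

In (ii) we may assume $|s-s_0|\ge\sqrt N$. Let first $s\le s_*$. Then
$\sgn(s_0-s)(\bar\eta_s-\log|w_0|)\ge2c|s-s_0|/N$ for small $c$. Outside a set of
probability $N^{-D}$, the event in (ii) therefore forces
$|\xi_s|\ge c'|s-s_0|/N$, and \eqref{subg} applies. For $s>s_*$, compare with the
index $\lfloor s_*\rfloor$ by \eqref{mono}, and decrease $c$.

For (iii), let $b_i$ be the eigenvalues of $B_{s-1}$. Given $\mathcal F_{s-1}$,
the variable $\xi_s$ has the law of
$\sum_i(b_i/a_{s-1}-1)|g_i|^2/\sum_i|g_i|^2$, with independent standard Gaussians
$g_i\in\F$. The coefficients are bounded and sum to zero. The sum of their
squares is $(N-s+1)^2\delta_{s-1}$, and $\delta_{s-1}/\delta\to1$ in probability
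by Lemma~\ref{l:prof}. By Lyapunov's theorem, the conditional law of
$\xi_s/\sqrt\delta$ converges in probability to $N(0,2/\beta)$. Successive
conditioning gives the joint convergence.
\end{proof}

\section{Proof of Theorems~\ref{t:L2} and~\ref{t:univ}}\label{s:fine}

\begin{proof}[Proof of Theorem~\ref{t:L2}]
We may assume that $f$ is real and $N$ is large. Put $\varepsilon:=N^{-\alpha}$
and $\phi(w):=f((w-w_0)/\varepsilon)$. We must show that $N\mathcal E(\phi)$ is
bounded in $L^2$. Expand
$\phi(e^{\eta+\ii\theta})=\sum_{m\in\Z}\phi_m(\eta)e^{\ii m\theta}$, and let
$\psi$ be the sum of the terms with $m\ne0$. Note that
$\int\psi\,\dd\rho_\Sigma=0$.

\emph{Step 1: the non-radial part.} For $z=e^{\eta+\ii\theta}$ and
$z'=e^{\eta'+\ii\theta'}$,
\[
W^{(2)}_{(s,s+m)}(z,z')=1-\frac{\cos m(\theta-\theta')}{\cosh m(\eta-\eta')} .
\]
Set $\eta_s:=+\infty$ for $s\le0$ and $\eta_s:=-\infty$ for $s>N$. Then
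\eqref{corr} with $k=1,2$ gives
\[
\E\Big(\sum_i\psi(\lambda_i)\Big)^2
=\sum_{m\ge1}\sum_{s\in\Z}\E\,Q_m(\eta_s,\eta_{s+m}),
\]
where
\[
Q_m(\eta,\eta'):=|\phi_m(\eta)|^2+|\phi_m(\eta')|^2
-\frac{2\Re\phi_m(\eta)\overline{\phi_m(\eta')}}{\cosh m(\eta-\eta')} .
\]
Put $\mathfrak e_m:=|\phi_m'|^2+m^2|\phi_m|^2$. Among functions with given values
at $\eta$ and $\eta'$, this energy is minimized by a combination of
$e^{\pm m\eta}$. The minimum is $m\coth(m|\eta-\eta'|)Q_m(\eta,\eta')$. Hence
\[
Q_m(\eta,\eta')\le\frac{\tanh(m|\eta-\eta'|)}m
\Big|\int_{\eta'}^\eta\mathfrak e_m\Big| .
\]
By \eqref{tilt},
$\E\,Q_m(\eta_s,\eta_{s+m})\le m^{-1}\E\int_{\eta_{s+m}}^{\eta_s}\mathfrak e_m$,
with the integral oriented. The same bound is immediate when an endpoint is
infinite. The sum over $s$ telescopes to $\int_\R\mathfrak e_m$. Therefore
\[
\E\Big(\sum_i\psi(\lambda_i)\Big)^2\le\sum_{m\ge1}\int_\R\mathfrak e_m
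\le\frac{\|\nabla\phi\|_{L^2}^2}{4\pi}=\frac{\|\nabla f\|_{L^2}^2}{4\pi}.
\]

\emph{Step 2: the radial part.} The angular average of $W^{(2)}_{(s,s+m)}$ is
$1$. So $\sum_i\phi_0(\log|\lambda_i|)$ has the same first two moments as
$\sum_s\phi_0(\eta_s)$. The function $\phi_0$ is supported within $C\varepsilon$
of $\log|w_0|$, and $|\phi_0^{(j)}|\le C\varepsilon^{1-j}$ for $j=0,1,2$.

Let $I$ be the set of $1\le s\le N$ with $|s-s_0|\le C'N\varepsilon$, where $C'$
is large. By Corollary~\ref{c:prof}(ii), the indices outside $I$ contribute at
most $C\varepsilon\sqrt Ne^{-cN\varepsilon^2}+o(1)\le C$ in $L^2$. By
Corollary~\ref{c:prof}(i) and Taylor's formula, outside an event of probability
$N^{-10}$ we have, for all $s\in I$,
\[
\phi_0(\eta_s)=\phi_0(\bar\eta_s)+\tfrac12\phi_0'(\bar\eta_s)\xi_s
+O\Big(\frac1{N\varepsilon}+\frac{\xi_s^2}\varepsilon\Big).
\]
Here we used $\alpha>0$ and $N\varepsilon^2\ge1$. The exceptional event is
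negligible, because all sums involved are $O(N)$. By \eqref{subg} and
$|I|\le CN\varepsilon$, the sum of the error terms is bounded in $L^2$. The sum of
the linear terms is a martingale with variance $O(\varepsilon)$. Finally,
$\phi_0$ has total variation $O(\varepsilon)$, so \eqref{HL} gives
\[
\sum_{s\in I}\phi_0(\bar\eta_s)
=\int_0^{s_*}\phi_0\big(\tfrac12\ell'(s)\big)\dd s+O(\varepsilon)
=N\int\phi\,\dd\rho_\Sigma+O(\varepsilon).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:univ}]
We use the coordinates $z=w_0e^{\sqrt\delta\zeta}$, with $\zeta=x+\ii\vartheta$.
By \eqref{delta}, they differ on compact sets by $O(N^{-1/2})$ from the
coordinates in the theorem. So we may use them in \eqref{corr}, with test
functions that converge uniformly to $F$ and are supported in a fixed compact
set. Put $p_s:=(s-s_0)\sqrt\delta$. Since $\ell'(0)=\log r_+^2$, the assumption on
$d$ means that $s_0\sqrt\delta\to2d$. Thus the $p_s$ fill $(-2d,\infty)$ with
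spacing $\sqrt\delta$.

\emph{Step 1: the weights.} Row and column factors cancel in
$W^{(2)}_{\mathbf s}$. With $p=(p_{s_1},\dots,p_{s_k})$, it therefore equals
\[
W(p,\zeta):=\frac{|\det[e^{-p_b\zeta_a}]|^2}{\per[e^{-2p_bx_a}]}.
\]
This function is continuous, and lies in $[0,k!]$ by the Cauchy--Schwarz
inequality. We claim that $W^{(1)}_{\mathbf s}=W(p,\zeta)+O(N^{-1/2})$, uniformly
in $\mathbf s$ and in bounded $\zeta$.

In $\mathcal N^{(1)}_{-\mathbf s}$, replace each pair of columns $(c_1,c_2)$ by
$(c_2-\bar w_0c_1,\,c_2-w_0c_1)$. This multiplies the determinant by
$(w_0-\bar w_0)^k$, and turns the $(a,b)$ block into
\[
\begin{pmatrix}(z_a-\bar w_0)z_a^{-s_b}&(z_a-w_0)z_a^{-s_b}\\
(\bar z_a-\bar w_0)\bar z_a^{-s_b}&(\bar z_a-w_0)\bar z_a^{-s_b}\end{pmatrix}.
\]
The terms that use only diagonal entries of the blocks add up to
$\prod_a|z_a-\bar w_0|^2\,\mathcal N^{(2)}_{-\mathbf s}$. Every other term
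contains a factor $O(N^{-1/2})$. A two-regular bipartite multigraph is a union of
two perfect matchings. So the powers of the $z_a$ in any term have modulus
\[
\prod_a|z_a|^{-s_{\pi(a)}-s_{\pi'(a)}}\le\per[|z_a|^{-2s_b}]
\]
for some permutations $\pi,\pi'$. As $\Im w_0\ge\tau$, the claim follows.

\emph{Step 2: the law of $z_s$.} For $\beta=2$, the argument of $z_s$ is uniform
given $R$. For $\beta=1$, the eigenvalues of $O_sR^{(s)}$ are real when $O_s$ is
a reflection, which has probability $1/2$. Otherwise the determinant is
$R_sR_{s+1}$, and the trace is $2\sqrt{R_sR_{s+1}(1+\epsilon_s)}\cos\theta$ with
$\theta$ uniform, where
\[
\epsilon_s:=\frac{(R_s-R_{s+1})^2+R_{s,s+1}^2}{4R_sR_{s+1}} .
\]
So $|z_s|^2=R_sR_{s+1}$. Given $R$, the argument $\chi\in(0,\pi)$ of $z_s$ has the
defective density
\[
\frac1{2\pi}\frac{\sin\chi}{\sqrt{\sin^2\chi+\epsilon_s}}\le\frac1{2\pi}.
\]
For bounded $p_s$, \eqref{chol} and Corollary~\ref{c:prof}(i) show that
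$\epsilon_s\to0$ in probability. In both cases, therefore, $\vartheta$ has
conditional density at most $\sqrt\delta/(2\pi)$. On compact sets this density is
asymptotically equal to $\sqrt\delta/(2\pi)$.

Define $x_s$ by $\log|w_0|+\sqrt\delta\,x_s=q^{-1}\sum_{0\le i<q}\eta_{s+i}$. It is
the real coordinate of $z_s$. For bounded $p_s$, Corollary~\ref{c:prof}(i) gives
\[
2x_s+p_s=\frac1{q\sqrt\delta}\sum_{0\le i<q}\xi_{s+i}+o(1)
\]
in probability. Recall that $q=2/\beta$. By Corollary~\ref{c:prof}(iii), these
variables are asymptotically independent standard Gaussians when their blocks are
disjoint.

\emph{Step 3: summation.} By Steps 1 and 2, H\"older's inequality and
Corollary~\ref{c:prof}(ii), the term with index $\mathbf s$ in \eqref{corr} is
bounded by
\[
C\delta^{k/2}\,\P\big(|x_{s_a}|\le C\text{ for all }a\big)
\le C\prod_a\sqrt\delta\,\big(e^{-cp_{s_a}^2}+N^{-D}\big).
\]
The tuples with overlapping blocks form a vanishing fraction of those with
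bounded $p$. By dominated convergence, the right side of \eqref{corr} tends to
\[
\int_{(-2d,\infty)^k}\dd p\int_{\C^k}F(\zeta)W(p,\zeta)
\prod_a\sqrt{\frac2\pi}\,e^{-(2x_a+p_a)^2/2}\,\frac{\dd^2\zeta_a}{2\pi}.
\]
Average over the permutations of $p$. This replaces $\prod_ae^{-2p_ax_a}$ by
$\per[e^{-2p_bx_a}]/k!$, which cancels the denominator of $W$. By Andr\'eief's
identity, the limit is $\int F\det[\widetilde K(\zeta_a,\zeta_b)]$, where
\[
\widetilde K(\zeta,\zeta')=\frac{e^{-x^2-x'^2}}\pi\int_{-2d}^\infty
e^{-p(\zeta+\overline{\zeta'})-p^2/2}\frac{\dd p}{\sqrt{2\pi}}
=e^{\ii x\vartheta}K_d(\zeta,\zeta')e^{-\ii x'\vartheta'} .
\]
The phases cancel in the determinant, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ACSS} D. Armentano, G. Chinta, S. Sahi, M. Shub, Random and mean Lyapunov
exponents for $GL_n(\R)$, \emph{Ergodic Theory Dynam. Systems} 44 (2024).

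\bibitem{BES} Z. Bao, L. Erd\H os, K. Schnelli, Local single ring theorem on
optimal scale, \emph{Ann. Probab.} 47 (2019), 1270--1334.

\bibitem{BD} A. Basak, A. Dembo, Limiting spectral distribution of sums of unitary
and orthogonal matrices, \emph{Electron. Commun. Probab.} 18 (2013).

\bibitem{BG1} F. Benaych-Georges, Exponential bounds for the support convergence
in the single ring theorem, \emph{J. Funct. Anal.} 268 (2015).

\bibitem{BG2} F. Benaych-Georges, Local single ring theorem, \emph{Ann. Probab.}
45 (2017), 3850--3885.

\bibitem{BYY} P. Bourgade, H.-T. Yau, J. Yin, Local circular law for random
matrices, \emph{Probab. Theory Related Fields} 159 (2014).

\bibitem{CES} G. Cipolloni, L. Erd\H os, D. Schr\"oder, Edge universality for
non-Hermitian random matrices, \emph{Probab. Theory Related Fields} 179 (2021).

\bibitem{DS} J.-P. Dedieu, M. Shub, On random and mean exponents for unitarily
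invariant probability measures on $GL_n(\C)$, \emph{Ast\'erisque} 287 (2003).

\bibitem{Ea} M. L. Eaton, \emph{Group Invariance Applications in Statistics},
Institute of Mathematical Statistics, 1989.

\bibitem{Ed} A. Edelman, The probability that a random real Gaussian matrix has
$k$ real eigenvalues, related distributions, and the circular law,
\emph{J. Multivariate Anal.} 60 (1997).

\bibitem{FZ} J. Feinberg, A. Zee, Non-Gaussian non-Hermitian random matrix theory:
phase transition and addition formalism, \emph{Nuclear Phys. B} 501 (1997).

\bibitem{FK} Y. V. Fyodorov, B. A. Khoruzhenko, On absolute moments of
characteristic polynomials of a certain class of complex random matrices,
\emph{Comm. Math. Phys.} 273 (2007).

\bibitem{GKZ} A. Guionnet, M. Krishnapur, O. Zeitouni, The single ring theorem,
\emph{Ann. of Math.} 174 (2011), 1189--1217.

\bibitem{GZ} A. Guionnet, O. Zeitouni, Support convergence in the single ring
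theorem, \emph{Probab. Theory Related Fields} 154 (2012).

\bibitem{HL} U. Haagerup, F. Larsen, Brown's spectral distribution measure for
$R$-diagonal elements in finite von Neumann algebras, \emph{J. Funct. Anal.} 176
(2000).

\bibitem{HS} U. Haagerup, H. Schultz, Brown measures of unbounded operators
affiliated with a finite von Neumann algebra, \emph{Math. Scand.} 100 (2007).

\bibitem{HZ} C.-W. Ho, P. Zhong, Deformed single ring theorems, arXiv:2210.11147.

\bibitem{KK} M. Kieburg, H. K\"osters, Exact relation between singular value and
eigenvalue statistics, arXiv:1601.02586.

\bibitem{Ko} E. Kostlan, On the spectra of Gaussian matrices,
\emph{Linear Algebra Appl.} 162--164 (1992), 385--388.

\bibitem{Ma} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials},
2nd ed., Oxford University Press, 1995.

\bibitem{MO} A. Maltsev, M. Osman, Bulk universality for complex non-Hermitian
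matrices with independent and identically distributed entries, arXiv:2310.11429.

\bibitem{Ri} B. Rider, A limit theorem at the edge of a non-Hermitian random
matrix ensemble, \emph{J. Phys. A} 36 (2003).

\bibitem{RV} M. Rudelson, R. Vershynin, Invertibility of random matrices: unitary
and orthogonal perturbations, \emph{J. Amer. Math. Soc.} 27 (2014).

\bibitem{WF} Y. Wei, Y. V. Fyodorov, On the mean density of complex eigenvalues
for an ensemble of random matrices with prescribed singular values,
\emph{J. Phys. A} 41 (2008).

\bibitem{Yin} J. Yin, The local circular law III: general case,
\emph{Probab. Theory Related Fields} 160 (2014).

\end{thebibliography}
\end{document}
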